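\documentclass{amsart}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ev}{ev}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lar}{\longrightarrow}

\title{Koszul Algebras of Given Codimension}
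\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R=Q/I$ be a commutative Koszul algebra over an arbitrary field, where $Q$ is a standard graded polynomial ring and $I$ is an ideal of height $c\ge 1$, minimally generated by $g$ quadrics. We prove that the Castelnuovo--Mumford regularity of $R$ is at most $c$; this bound is sharp. We also prove that the projective dimension $p$ of $R$ over $Q$ is less than $g+7c$, and that the $i$th Betti number of $R$ is at most $\binom{3c}{c}\binom pi$. Thus the bounds on the projective dimension and on the sum of the Betti numbers suggested by a question of Avramov, Conca, and Iyengar hold up to errors that depend only on the codimension.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of the Betti table of a Koszul algebra. Let $Q$ be a standard graded polynomial ring over a field $k$, let $I$ be an ideal of height $c$ minimally generated by $g\ge 1$ quadrics, and set $R=Q/I$. The Betti table of $R$ records the numbers $\beta^Q_{i,j}(R):=\rank_k\Tor^Q_i(R,k)_j$. Its width is measured by the projective dimension $\pdim_QR$, and its height by the regularity
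\[
\reg_QR:=\max\{j-i\mid \beta^Q_{i,j}(R)\ne 0\}\,.
\]
Both can be large. The regularity can be doubly exponential in the number of variables~\cite{Ko}, and the projective dimension can reach $c(g-c+1)$; see \cite{HMMS, GMM}.

Much better behavior is expected when $R$ is \emph{Koszul}, meaning that $k$ has a linear free resolution over $R$. In that case $\beta^Q_{i,j}(R)=0$ for $j>2i$, by results of Backelin~\cite{Ba} and Kempf~\cite{Ke}, and hence $\reg_QR\le\pdim_QR$. Avramov, Conca, and Iyengar~\cite{ACI} proved that in addition $\beta^Q_{i,2i}(R)=0$ for $i>c$. Guided by the Taylor resolution of a monomial ideal, they raised the following question on the total Betti numbers $\beta^Q_i(R):=\sum_j\beta^Q_{i,j}(R)$; see \cite[Question~6.5]{ACI}.

\begin{question}
\label{qu:aci}
Does every Koszul algebra $R$ satisfy $\beta_i^Q(R)\le\binom gi$ for all $i$? Does it at least satisfy $\pdim_QR\le g$?
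\end{question}

The answer is positive when $I$ has a Gr\"obner basis of quadrics, possibly after a deformation. Boocher, Hassanzadeh, and Iyengar~\cite{BHI}, whose work is the starting point of ours, proved that it is positive for $g\le 3$. Mastroeni~\cite{Ma} settled the case $g=c+1$, and Mantero and Mastroeni~\cite{MM} the case $g=4$. For arbitrary $g$ and $c$ there is the bound on projective dimension due to Ananyan and Hochster~\cite{AH}, which holds for all ideals generated by quadrics and is exponential in $g$.

We prove that every Koszul algebra, over any field, satisfies
\begin{align}
\reg_QR&\le c\,, \label{eq:intro-reg}\\
\pdim_QR&< g+7c\,, \label{eq:intro-pd}\\
\beta^Q_i(R)&\le\binom{3c}{c}\binom{\pdim_QR}{i}\quad\text{for all $i$.} \label{eq:intro-betti}
\end{align}
These are Theorems~\ref{th:reg}, \ref{th:pd}, and~\ref{th:betti}, respectively.

The first inequality replaces the projective dimension by the codimension in the bound $\reg_QR\le\pdim_QR$, and it is sharp for all $g$ and $c$. It was known for Cohen--Macaulay rings, where these two numbers agree, and for monomial ideals~\cite{HV}. It implies $\reg_QR\le g$, which is the bound on regularity predicted by Question~\ref{qu:aci}. It also implies that the regularity of a Koszul domain over an algebraically closed field is less than its degree. For arbitrary domains no polynomial in the degree bounds the regularity, by a theorem of McCullough and Peeva~\cite{MP}.

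The other two inequalities do not settle Question~\ref{qu:aci} as posed. They show that, in each fixed codimension, it predicts the largest possible projective dimension correctly up to an additive constant, and the largest possible sum of the Betti numbers up to a constant factor; see Corollary~\ref{co:asymptotic}. Without the Koszul hypothesis the first of these statements fails in every codimension $c\ge2$, by the examples mentioned above. We obtain the exact bound $\pdim_QR\le g$ in two situations: when the analytic spread of $I$ is at most $g-8c$, and when $I$ lies in an ideal generated by three linear forms.

As in \cite{ACI, BHI}, the Koszul property enters through the minimal model of $R$. In Section~\ref{se:regularity} we deduce \eqref{eq:intro-reg} from a result that holds for all local rings. It implies that any product of $c+1$ Koszul homology classes of positive degree is zero, which extends a theorem of Bruns~\cite{Br} on classes of degree one. In Section~\ref{se:filtration} we combine the minimal model with Clifford modules, to get a resolution of a direct sum of copies of $R$ that is filtered by linear complexes. Section~\ref{se:betti} extracts \eqref{eq:intro-pd} and \eqref{eq:intro-betti} from this filtration.

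\begin{center}
  $\ast \ \ \ast \ \ \ast$
\end{center}
\noindent
From now on $k$ is a field, $Q$ is a standard graded polynomial ring over $k$ in $e$ variables, $I$ is a nonzero homogeneous ideal contained in $Q_{\geqslant2}$, and $R:=Q/I$. We write $g$ for the minimal number of generators of $I$ and $c$ for its height. The Koszul complex resolving $k$ over $Q$ is denoted $K$.

\section{Koszul homology and regularity}
\label{se:regularity}

The goal of this section is the bound on regularity, Theorem~\ref{th:reg}. We begin with the facts about DG algebra resolutions that are used throughout the paper.

An element $v$ of a complex of graded modules has a homological degree $|v|$ and an internal degree $\deg(v)$. We call $\deg(v)-|v|$ the \emph{weight} of $v$. Differentials raise weight by one, and the $j$th row of the Betti table of $R$ describes the part of $\Tor^Q(R,k)$ of weight $j$.

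\subsubsection*{Minimal models}
Let $Q[X]$ be a minimal model of $R$ over $Q$; see \cite[\S7.2]{Av}. This is a DG algebra resolution of $R$, obtained by adjoining to $Q$, for each $i\ge1$, a finite set $X_i$ of variables of homological degree $i$. The variables are exterior for odd $i$ and polynomial for even $i$, and the same convention applies to all variables adjoined below. The differential maps $X_1$ bijectively onto a minimal generating set of $I$, which can be prescribed. With $k[X]:=k\otimes_QQ[X]$ one has
\[
H(k[X])\cong\Tor^Q(R,k)\,.
\]
The degrees of the variables are determined by the graded Poincar\'e series of $k$ over $R$. In particular, one has the following statement; see \cite[Theorem~7.2.6]{Av} and \cite[\S3]{BHI}.
\begin{equation}
\label{eq:koszul}
\text{If $R$ is Koszul, then every variable in $X$ has weight one.}
\end{equation}
In that case the weight of a monomial in $Q[X]$ is the number of its factors, the variables of $Q$ included.

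\subsubsection*{Products in Koszul homology}
The next result involves neither gradings nor the Koszul property.

\begin{theorem}
\label{th:null}
Let $(A,\fn,k)$ be a regular local ring and $J\subseteq\fn$ an ideal of height $c$. Let $A[X]$ be a DG algebra resolution of $A/J$, where $X$ is a set of variables of positive homological degree, and set $k[X]:=k\otimes_AA[X]$. The ideal $(X)^{c+1}$ is a subcomplex of $k[X]$, and its inclusion into $k[X]$ is homotopic to zero.
\end{theorem}

Recall that a module $M$ over a local ring is a \emph{balanced big Cohen--Macaulay module} if every system of parameters of the ring is an $M$-regular sequence; this includes the condition that the maximal ideal does not multiply $M$ onto itself. Every noetherian local ring has such a module. This is due to Hochster~\cite{Ho} for rings containing a field, which is the only case needed for graded algebras, and to Andr\'e~\cite{An} in general; see also \cite[\S8.5]{BH}. The following property of these modules is standard, and we include its short proof.

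\begin{lemma}
\label{le:big}
Let $A$ be a regular local ring, $\fp$ a prime ideal of height $c$, and $M$ a balanced big Cohen--Macaulay module over $A/\fp$. Then $\Tor^A_i(N,M)=0$ for all $i>c$ and all finitely generated $A$-modules $N$.
\end{lemma}

\begin{proof}
Let $i$ be the largest integer such that $\Tor^A_i(N,M)\ne0$ for some finitely generated module $N$. Since $N$ has a prime filtration, there is a prime ideal $\fq$ with $H:=\Tor_i^A(A/\fq,M)\ne 0$. Choose $\fq$ maximal with this property, and let $h$ be its height.

For $r\notin\fq$ the modules $\Tor^A_i(A/(\fq,r),M)$ and $\Tor^A_{i+1}(A/(\fq,r),M)$ vanish, by the choice of $\fq$ and $i$. Thus $r$ acts bijectively on $H$. This gives the first isomorphism below, and the self-duality of the Koszul complex of the regular local ring $A_\fq$ gives the second:
\[
H\cong\Tor_i^{A_\fq}(k(\fq),M_\fq)\cong\Ext^{h-i}_{A_\fq}(k(\fq),M_\fq)\,.
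\]
In particular $M_\fq\ne0$, so $\fq\supseteq\fp$. The ideal $\fq/\fp$ has height $h-c$, so it contains $h-c$ elements that are part of a system of parameters of $A/\fp$. They form an $M$-regular sequence, whence $\Ext^j_{A_\fq}(k(\fq),M_\fq)=0$ for $j<h-c$. It follows that $i\le c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:null}]
Set $\overline A:=A/J$ and $\overline A[X]:=\overline A\otimes_AA[X]$. The differential of $A[X]$ maps $X_1$ into $J$, so the differential of $\overline A[X]$ vanishes on $X_1$. Therefore the ideal $(X)$ of $\overline A[X]$, which consists of the elements of positive homological degree, is a subcomplex. By the Leibniz rule so is
\[
F:=(X)^{c+1}\overline A[X]\,.
\]
It is a complex of free $\overline A$-modules, and $F_i=0$ for $i\le c$.

Choose a prime ideal $\fp\supseteq J$ of height $c$, a balanced big Cohen--Macaulay module $M$ over $A/\fp$, and an element $u\in M\setminus\fn M$. Consider the morphism of complexes of $\overline A$-modules
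\[
\theta\colon F\lar M\otimes_{\overline A}\overline A[X]=M\otimes_AA[X]\,,\qquad \theta(v)=u\otimes v\,.
\]
The homology of the target is $\Tor^A(M,A/J)$, which vanishes in degrees above $c$ by Lemma~\ref{le:big}. The source consists of free modules and lies in degrees above $c$. Hence $\theta$ is homotopic to zero, and so is
\[
k\otimes_{\overline A}\theta\colon (X)^{c+1}k[X]\lar (M/\fn M)\otimes_kk[X]\,.
\]
Choose a $k$-linear map $M/\fn M\to k$ that sends the class of $u$ to $1$. Composing $k\otimes_{\overline A}\theta$ with the induced morphism to $k[X]$ yields the inclusion in the statement.
\end{proof}

\begin{corollary}
\label{co:products}
Let $S$ be a noetherian local ring and set $c:=\edim S-\dim S$. In the Koszul homology algebra of $S$, any product of $c+1$ classes of positive degree is zero.
\end{corollary}

\begin{proof}
Write the completion of $S$ as $A/J$, with $(A,\fn,k)$ regular and $J\subseteq\fn^2$. Then $J$ has height $c$, and the Koszul homology algebra of $S$ is isomorphic to $H(k[X])$, in the notation of Theorem~\ref{th:null}. A product of $c+1$ cycles of positive degree lies in $(X)^{c+1}$.
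\end{proof}

\begin{remark}
For classes of degree one, and rings containing a field, Corollary~\ref{co:products} is due to Bruns~\cite{Br}. With the projective dimension of $A/J$ in place of $c$, Theorem~\ref{th:null} for minimal models follows from a bound on Lusternik--Schnirelmann category due to B{\o}gvad and Halperin~\cite{BoH}; see also \cite[\S1]{BGP}. The use of big Cohen--Macaulay modules to trade depth for dimension follows the proofs of the intersection and syzygy theorems, for which see \cite[Chapter~9]{BH}.
\end{remark}

\subsubsection*{Regularity}
We return to graded algebras.

\begin{theorem}
\label{th:reg}
If $R$ is Koszul, then $\reg_QR\le c$.
\end{theorem}

\begin{proof}
By \eqref{eq:koszul}, an element of $k[X]$ of weight $j$ lies in $(X)^j$. Apply Theorem~\ref{th:null} to the localization of $Q[X]$ at the homogeneous maximal ideal of $Q$. It shows that every cycle of $k[X]$ of weight greater than $c$ is a boundary. Thus $\beta^Q_{i,i+j}(R)=0$ for $j>c$.
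\end{proof}

\begin{remark}
\label{re:sharp}
Given $1\le c\le g$, write $g=g_1+\cdots+g_c$ with each $g_l\ge1$, and consider the ideal
\[
I:=\sum_{l=1}^c\,(x_ly_{l1},\dots,x_ly_{lg_l})
\]
in the polynomial ring on all the variables that occur. It has height $c$ and is generated by $g$ quadratic monomials, so $R$ is Koszul. The $l$th summand is isomorphic, up to a shift, to an ideal generated by $g_l$ variables, and distinct summands involve disjoint sets of variables. Therefore
\[
\reg_QR=c\,,\qquad \pdim_QR=g\,,\qquad\text{and}\qquad\beta^Q_i(R)=\binom gi\quad\text{for all $i$.}
\]
\end{remark}

\begin{corollary}
If $k$ is algebraically closed and $R$ is a Koszul domain, then $\reg_QR\le\deg R-1$. If moreover $\deg R\ge2c$, then the Eisenbud--Goto inequality $\reg_QR\le\deg R-c$ holds.
\end{corollary}

\begin{proof}
A nondegenerate projective variety of codimension $c$ has degree at least $c+1$. Both assertions now follow from Theorem~\ref{th:reg}.
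\end{proof}

\section{Clifford modules and a filtered resolution}
\label{se:filtration}

In this section $R$ is Koszul and $k$ is algebraically closed. When $I$ lies in an ideal generated by a few linear forms, the minimal model of $R$ has a filtration whose subquotients are linear complexes over the polynomial ring in the remaining variables. In general there is no such ideal, because $I$ may contain quadrics of large rank. We isolate these quadrics and then use Clifford modules to take their square roots.

\subsubsection*{Linear sections}
Given a subspace $G\subseteq Q_1$, let $W_G$ be the image of $I_2$ in the polynomial ring $Q/(G)$. We say that $G$ is \emph{admissible} if $W_G$ has no linear syzygies, that is, if the multiplication map $(Q/(G))_1\otimes_kW_G\to (Q/(G))_3$ is injective.

\begin{lemma}
\label{le:section}
There is an admissible subspace $G$ such that the numbers $a:=\rank_kG$ and $m:=\rank_kW_G$ satisfy
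\[
m\le c\qquad\text{and}\qquad a+m\le 2c\,.
\]
\end{lemma}

\begin{proof}
We first find a subspace that satisfies the inequalities, by the classical computation of the second fundamental form. Let $\fp\supseteq I$ be a prime ideal of height $c$, and let $\eta\in k^e$ be a smooth point of the affine variety it defines. For $f\in\fp$ let $d_\eta f\in Q_1$ be the linear term of the Taylor expansion of $f$ at $\eta$. By smoothness, $G:=\{d_\eta f\mid f\in\fp\}$ has rank $c$, and the lowest order term of the Taylor expansion of any element of $\fp$ lies in the ideal $(G)$. If $f\in I_2$ and $d_\eta f=0$, then $f(\eta+x)=f(x)$, and so $f\in(G)$. Thus $W_G$ is a quotient of $d_\eta(I_2)$, and its rank is at most $c$.

Suppose $G$ satisfies the inequalities and is not admissible. Write a nonzero linear syzygy of $W_G$ as $\sum_{i=1}^rv_i\otimes h_i$, with $r$ minimal. The linear forms $v_1,\dots,v_r$ are then linearly independent, and so are the quadrics $h_1,\dots,h_r$. Since $\sum_i v_ih_i=0$ and $v_1,\dots,v_r$ is a regular sequence, each $h_i$ lies in $(v_1,\dots,v_r)$. Adjoin to $G$ liftings of the $v_i$. This raises $a$ by $r$ and lowers $m$ by at least $r$, so the inequalities persist. After finitely many such steps $G$ is admissible.
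\end{proof}

For the rest of this section $G$ is any admissible subspace, and $a$ and $m$ are the ranks of $G$ and $W_G$. Choose a basis $x_1,\dots,x_a$ of $G$, extend it by $y_1,\dots,y_n$ to a basis of $Q_1$, and set $P:=k[y_1,\dots,y_n]$. Thus $e=n+a$. Choose a basis $f_1,\dots,f_g$ of $I_2$ such that
\[
f_l-q_l\in(G)\quad\text{for $l\le m$}\qquad\text{and}\qquad f_l\in(G)\quad\text{for $l>m$}\,,
\]
where $q_1,\dots,q_m\in P_2$ are linearly independent and have no linear syzygies.

\subsubsection*{Operators on the model}
Let $Q[X]$ be a minimal model of $R$ in which $X_1=\{z_1,\dots,z_g\}$ and $d(z_l)=f_l$. Set
\[
Y:=\{x_1,\dots,x_a\}\cup\{z_{m+1},\dots,z_g\}\cup X_{\geqslant2}\,,
\]
so that $Q[X]=P[z_1,\dots,z_m][Y]$. We write $kY$ for the vector space with basis $Y$.

\begin{lemma}
\label{le:operators}
The ideal $(Y)$ of $Q[X]$ is a subcomplex. There are $k$-linear derivations $u_1,\dots,u_n$ and $\chi_1,\dots,\chi_m$ of $k[Y]$, of homological degrees $-1$ and $-2$ respectively, that preserve $kY$ and satisfy
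\begin{equation}
\label{eq:linear-part}
d(v)\equiv\sum_{\alpha=1}^ny_\alpha u_\alpha(v)+\sum_{l=1}^mz_l\chi_l(v)\mod (Y)^2\qquad\text{for $v\in kY$.}
\end{equation}
The $\chi_l$ commute with each other and with the $u_\alpha$.
\end{lemma}

\begin{proof}
Let $E:=P[z_1,\dots,z_m]$ be the Koszul complex on $q_1,\dots,q_m$, with differential $\partial$, and let $\pi\colon Q[X]\to E$ be the homomorphism of algebras that sets $Y$ to zero. We verify that $\pi d(v)=0$ for $v\in Y$. By \eqref{eq:koszul}, this element has weight two.

For $|v|\le1$ the claim holds by the choice of the $f_l$, and so $\pi d=\partial\pi$ on $Q[X_1]$. If $|v|=2$, it follows that $\pi d(v)$ is a cycle in $\bigoplus_{l\le m}P_1z_l$. It is thus a linear syzygy of $q_1,\dots,q_m$, hence zero. Therefore $\pi d=\partial\pi$ on $Q[X_{\leqslant2}]$. If $|v|=3$, then $\pi d(v)$ is a cycle that is a $k$-linear combination of the products $z_lz_{l'}$, and it is zero since the $q_l$ are linearly independent. If $|v|\ge4$, then $\pi d(v)=0$ because nonzero elements of $E_{\geqslant 3}$ have weight at least three.

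Thus $d(v)$ is an element of $(Y)$ of weight two, so \eqref{eq:linear-part} defines linear endomorphisms $u_\alpha$ and $\chi_l$ of $kY$. Apply $d$ to \eqref{eq:linear-part}. In $(Y)/(Y)^2=E\otimes_kkY$ one gets
\[
0=\sum_{\alpha,\alpha'}y_\alpha y_{\alpha'}u_{\alpha'}u_\alpha(v)+\sum_lq_l\chi_l(v)
+\sum_{\alpha,l}y_\alpha z_l(\chi_lu_\alpha-u_\alpha\chi_l)(v)-\sum_{l,l'}z_lz_{l'}\chi_{l'}\chi_l(v)\,.
\]
The coefficients of $y_\alpha z_l$ and of $z_lz_{l'}$ give the commutation relations on $kY$. Extend the $u_\alpha$ and $\chi_l$ to derivations of $k[Y]$. The relations persist, as a commutator of derivations is a derivation.
\end{proof}

\subsubsection*{Clifford modules}
The next lemma is the basic step in the construction of linear maximal Cohen--Macaulay modules over quadrics and complete intersections~\cite{BEH, HUB}. Note that $q_1,\dots,q_m$ need not be a regular sequence.

\begin{lemma}
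\label{le:clifford}
There exist a nonzero finite dimensional $k$-vector space $C$ and commuting $P$-linear endomorphisms $s_1,\dots,s_m$ of $P\otimes_kC$, given by matrices of linear forms, such that $s_l^2$ is multiplication by $q_l$.
\end{lemma}

\begin{proof}
Write $q_l=\sum_\alpha y_\alpha h_\alpha$ with $h_\alpha\in P_1$, and let $C_l$ be the exterior algebra of $k^n$. On $P\otimes_kC_l$, let $s_l$ be the sum of exterior multiplication by the vector $(y_\alpha)$ and contraction with the covector $(h_\alpha)$. Then $s_l^2=q_l$. Take $C:=C_1\otimes_k\cdots\otimes_kC_m$, with $s_l$ acting on the $l$th factor, without signs. When $m=0$ take $C:=k$.
\end{proof}

We place $C$ in homological and internal degree zero, and set $\mu:=\rank_kC$. Then $P\otimes_kC$ is a graded module over the standard graded ring
\[
P':=P[s_1,\dots,s_m]/(s_1^2-q_1,\dots,s_m^2-q_m)\,.
\]
Adjoin to the DG algebra $P'\otimes_PQ[X]$ variables $t_1,\dots,t_m$ of homological degree zero and $w_1,\dots,w_m$ of homological degree one, all of internal degree one, with $d(w_l)=t_l-s_l$. Call the resulting DG algebra $B$, and set
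\[
T:=(P\otimes_kC)\otimes_{P'}B\,.
\]
The elements $t'_l:=t_l-s_l$ can be used as variables in place of the $t_l$. This gives an isomorphism of complexes of graded $Q$-modules
\[
T\cong C\otimes_kQ[X]\otimes_kk[t',w]\,,
\]
whose last factor is the Koszul complex resolving $k$ over $k[t'_1,\dots,t'_m]$. Thus $T$ is a resolution of $\mu$ copies of $R$. We denote its augmentation by
\[
\varepsilon\colon T\xrightarrow{\ \simeq\ }C\otimes_kR\,.
\]

\subsubsection*{The filtration}
For $l\le m$ set $z'_l:=z_l+s_lw_l$. Since $s_l^2=q_l$, one has
\begin{equation}
\label{eq:dz}
d(z'_l)=s_lt_l+(f_l-q_l)\,.
\end{equation}
Write $f_l-q_l\equiv\sum_\alpha y_\alpha b_{l\alpha}$ modulo $(G)^2$, with $b_{l\alpha}\in G$, and set
\[
Z:=Y\cup\{t_1,\dots,t_m\}\cup\{z'_1,\dots,z'_m\}\,.
\]
The elements of $Z$ have weight one, and the $w_l$ have weight zero. As a graded algebra $B$ is equal to $P'[w][Z]$. By Lemma~\ref{le:operators} and \eqref{eq:dz}, the ideal $(Z)$ of $B$ is a subcomplex. Hence $T$ is filtered by the subcomplexes of $Q$-modules
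\[
T^j:=(P\otimes_kC)\otimes_{P'}(Z)^j\qquad\text{for $j\ge0$}\,.
\]
Let $k[Z]^{j}$ be the span of the monomials in $Z$ with exactly $j$ factors, and set
\[
D^j:=C\otimes_kk[w]\otimes_kk[Z]^{j}\qquad\text{and}\qquad D:=\bigoplus_{j\ge0}D^j\,.
\]
All elements of $D^j$ have weight $j$. One has $T^j/T^{j+1}=P\otimes_kD^j$, and $G$ acts on this complex as zero. The part of $T^j$ of homological degree zero and internal degree $j$ is
\begin{equation}
\label{eq:bottom}
(T^j_0)_j=D^j_0=C\otimes_kk[x,t]_j\,,
\end{equation}
where $k[x,t]$ is the polynomial ring on the $a+m$ variables $x_1,\dots,x_a,t_1,\dots,t_m$.

We need a formula for the differential of $\bigoplus_jT^j/T^{j+1}=P\otimes_kD$. The differential of $B$ induces a $P'$-linear derivation of $\bigoplus_j(Z)^j/(Z)^{j+1}=P'[w][Z]$. By \eqref{eq:linear-part}, \eqref{eq:dz}, and the equality $z_l=z_l'-s_lw_l$, that derivation is given on the variables by
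\[
w_l\mapsto-s_l\,,\qquad t_l\mapsto0\,,\qquad z'_l\mapsto s_lt_l+\sum_\alpha y_\alpha b_{l\alpha}\,,\qquad
v\mapsto\sum_\alpha y_\alpha u_\alpha(v)-\sum_ls_lw_l\chi_l(v)
\]
for $v\in Y$. Extend $u_\alpha$ and $\chi_l$ to derivations of $k[w][Z]$ that vanish on the variables $w$, $t$, and $z'$, and write the action of $s_l$ on $P\otimes_kC$ as $\sum_\alpha y_\alpha s_{l\alpha}$, with $s_{l\alpha}$ endomorphisms of $C$. The differential of $P\otimes_kD$ is then $\sum_\alpha y_\alpha U_\alpha$, where $U_\alpha$ is the $k$-linear endomorphism of $D$ given by
\begin{equation}
\label{eq:U}
U_\alpha=u_\alpha+\sum_{l=1}^m\Bigl(-s_{l\alpha}\frac{\partial}{\partial w_l}
+(s_{l\alpha}t_l+b_{l\alpha})\frac{\partial}{\partial z'_l}-s_{l\alpha}w_l\chi_l\Bigr)\,.
\end{equation}
For $\eta\in k^n$ we set $U_\eta:=\sum_\alpha\eta_\alpha U_\alpha$ and $u_\eta:=\sum_\alpha\eta_\alpha u_\alpha$.

The point of the construction is that $T^j$ carries the whole $j$th row of the Betti table.

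\begin{proposition}
\label{pr:row}
For all $i,j\ge0$, the map induced by $\varepsilon$ is a surjection
\[
H_i(K\otimes_QT^j)_{i+j}\lar C\otimes_kH_i(K\otimes_QR)_{i+j}\,.
\]
\end{proposition}

\begin{proof}
For each $h$, the complex $T^h/T^{h+1}=P\otimes_kD^h$ is a bounded below complex of free $P$-modules on which $G$ acts as zero. Therefore $K\otimes_Q(T^h/T^{h+1})$ is quasi-isomorphic to $\bigwedge G\otimes_kD^h$, where $\bigwedge G$ has weight zero. Its homology is thus concentrated in weight $h$. It follows that the homology of $K\otimes_Q(T/T^j)$ is concentrated in weights less than $j$, so the map
\[
H_i(K\otimes_QT^j)_{i+j}\lar H_i(K\otimes_QT)_{i+j}
\]
is surjective. It remains to note that $K\otimes_Q\varepsilon$ is a quasi-isomorphism.
\end{proof}

\subsubsection*{Specializations}
We have little control over the size of $D$ in positive homological degrees, since it involves all the variables of the minimal model. The next lemma provides small quotients of $D$ on which most of the operators $U_\eta$ still act. In it $\ell:=\dim k[f_1,\dots,f_g]$ is the analytic spread of $I$.

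\begin{lemma}
\label{le:specialize}
For each point $\omega\in k^{a+m}$ there exist a subspace $L_\omega\subseteq k^n$ and a surjective map $\rho_\omega\colon D\to D(\omega)$ of vector spaces, graded by homological degree, with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item The codimension of $L_\omega$ in $k^n$ is at most $\min\{g-m,\ell\}$.
\item The kernel of $\rho_\omega$ is stable under $U_\eta$ for each $\eta\in L_\omega$.
\item In homological degree zero, $\rho_\omega$ is the map $C\otimes_kk[x,t]\to C$ of evaluation at $\omega$.
\item For each real number $0<\lambda<1$ there is an inequality
\[
\sum_{i\ge0}\rank_kD(\omega)_i\,\lambda^i\le\mu\Bigl(\frac{1+\lambda}{1-\lambda}\Bigr)^m\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega=(\xi,\tau)$ with $\xi\in k^a$ and $\tau\in k^m$. Let $\ev\colon k[Y]\to k$ be the homomorphism of algebras that evaluates $x_1,\dots,x_a$ at $\xi$ and vanishes in positive homological degrees. Set
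\[
L_\omega:=\{\eta\in k^n\mid \ev(u_\eta(z_l))=0\text{ for $m<l\le g$}\}\,.
\]
Its codimension is at most $g-m$. For $l>m$ one has $u_\alpha(z_l)=\partial f_l/\partial y_\alpha$. So the codimension is also at most the rank of the Jacobian matrix of $f_1,\dots,f_g$, which is at most $\ell$. This proves (1).

For $\nu\in\mathbb N^m$ write $\chi^\nu:=\chi_1^{\nu_1}\cdots\chi_m^{\nu_m}$, and set
\[
\fb:=\{h\in k[Y]\mid\ev(\chi^\nu(h))=0\text{ for all $\nu\in\mathbb N^m$}\}\,.
\]
By the Leibniz rule $\fb$ is an ideal. It is stable under the $\chi_l$, because these commute. The functional $\ev\circ\chi^\nu$ vanishes outside homological degree $2(\nu_1+\cdots+\nu_m)$. Thus $\fb$ is homogeneous for the homological grading, and the Hilbert series of $k[Y]/\fb$ for that grading is coefficientwise at most $(1-\lambda^2)^{-m}$.

Let $\eta\in L_\omega$. The map $\ev\circ u_\eta$ vanishes on the variables in $Y$ of homological degree one, by the definition of $L_\omega$, and on the other variables for reasons of degree. By the Leibniz rule it vanishes on $k[Y]$. Since $u_\eta$ commutes with the $\chi_l$, one gets $\ev\circ\chi^\nu\circ u_\eta=0$ for all $\nu$, that is, $u_\eta(k[Y])\subseteq\fb$.

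Now let $\rho_\omega$ be the canonical map from $D=C\otimes_kk[w,z']\otimes_kk[t]\otimes_kk[Y]$ onto
\[
D(\omega):=C\otimes_kk[w,z']\otimes_k\frac{k[t]}{(t_1-\tau_1,\dots,t_m-\tau_m)}\otimes_k\frac{k[Y]}{\fb}\,.
\]
Its kernel is stable under endomorphisms of $C$, under multiplication by elements of $k[w][Z]$, and under $\partial/\partial w_l$ and $\partial/\partial z'_l$. By the preceding paragraphs it is also stable under the $\chi_l$, and under $u_\eta$ for $\eta\in L_\omega$. Thus (2) follows from \eqref{eq:U}. Property (3) holds because in homological degree zero $\fb$ is the ideal of the point $\xi$. Finally, $k[w,z']$ is an exterior algebra on $2m$ variables of degree one, so the Hilbert series of $D(\omega)$ is coefficientwise at most $\mu(1+\lambda)^{2m}(1-\lambda^2)^{-m}$. This is (4).
\end{proof}

\section{Betti numbers and projective dimension}
\label{se:betti}

We now apply the filtration to Question~\ref{qu:aci}. Each proof begins with the following reduction.

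\begin{remark}
\label{re:reduction}
Let $R$ be Koszul. Extend $k$ to its algebraic closure, and then factor out from $Q$ and $R$ a maximal $R$-regular sequence of linear forms. The new algebra is again Koszul; see \cite[\S3.1]{CDR}. The graded Betti numbers and the height $c$ do not change, and the analytic spread does not increase. We may thus assume that $k$ is algebraically closed and $\depth R=0$, so that $\pdim_QR=e$.
\end{remark}

\subsubsection*{Betti numbers}
The first application is a direct count.

\begin{theorem}
\label{th:betti}
If $R$ is Koszul and $p:=\pdim_QR$, then for all $i,j\ge0$ there are inequalities
\[
\beta^Q_{i,i+j}(R)\le\binom{2c+j-1}{j}\binom pi\qquad\text{and}\qquad\beta^Q_i(R)\le\binom{3c}{c}\binom pi\,.
\]
\end{theorem}

\begin{proof}
By Remark~\ref{re:reduction} we may assume $p=e$. Carry out the construction of Section~\ref{se:filtration} with $G$ as in Lemma~\ref{le:section}. The map $\varepsilon$ vanishes in positive homological degrees. Hence, by \eqref{eq:bottom}, the map $K\otimes_Q\varepsilon$ sends the part of $K\otimes_QT^j$ of homological degree $i$ and internal degree $i+j$ into
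\[
\textstyle\bigwedge^iQ_1\otimes_k\varepsilon(C\otimes_kk[x,t]_j)\,.
\]
Proposition~\ref{pr:row} therefore yields
\[
\mu\,\beta^Q_{i,i+j}(R)\le\mu\binom ei\rank_kk[x,t]_j\,.
\]
As $k[x,t]$ has $a+m\le2c$ variables, the first inequality follows. By Theorem~\ref{th:reg} only the rows with $j\le c$ contribute to $\beta_i^Q(R)$, and $\sum_{j=0}^c\binom{2c+j-1}{j}=\binom{3c}{c}$. This gives the second inequality.
\end{proof}

\subsubsection*{Projective dimension}
When $\depth R=0$, the socle of $R$ gives rise to copies of the Koszul complex inside $T^j$.

\begin{lemma}
\label{le:socle}
In the setting of Section~\ref{se:filtration}, let $\sigma$ be a nonzero element of degree $j$ in the socle of $R$. Then $j\le c$, and there is a morphism of complexes of graded $Q$-modules
\[
\varphi\colon K(-j)\otimes_kC\lar T^j
\]
such that $\varepsilon\varphi(1\otimes v)=v\otimes\sigma$ for all $v\in C$.
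\end{lemma}

\begin{proof}
One has $\beta^Q_{e,e+j}(R)\ne0$, so $j\le c$ by Theorem~\ref{th:reg}. The complex $K$ is self-dual. Thus, for any complex $F$ of graded $Q$-modules, $H_e(K\otimes_QF)_{e+j}$ is naturally identified with the space of homotopy classes of morphisms $K(-j)\to F$. When $F$ is a module, this space is the part of degree $j$ of its socle. Now use Proposition~\ref{pr:row}, with $i=e$, to lift $v\otimes\sigma$ for each $v$ in a basis of $C$.
\end{proof}

The Koszul complex is too large to fit into the spaces $D(\omega)$ unless the subspaces $L_\omega$ are small. This is the idea of the next proof.

\begin{theorem}
\label{th:pd}
If $R$ is Koszul and $\ell$ is the analytic spread of $I$, then
\[
\pdim_QR<g+7c\qquad\text{and}\qquad\pdim_QR<\ell+8c\,.
\]
In particular, $\pdim_QR\le g$ holds whenever $\ell\le g-8c$.
\end{theorem}

\begin{proof}
We make the reduction in Remark~\ref{re:reduction}, so that $\pdim_QR=e=n+a$, and take $G$ as in Lemma~\ref{le:section}. Let $j\le c$ and $\varphi$ be as in Lemma~\ref{le:socle}. Set
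\[
\kappa:=n-\min\{g-m,\ell\}\qquad\text{and}\qquad N:=\rank_kk[x,t]_j\,.
\]
We claim that for $0<\lambda<1$ there is an inequality
\begin{equation}
\label{eq:key}
(1+\lambda)^\kappa\le N\Bigl(\frac{1+\lambda}{1-\lambda}\Bigr)^m\,.
\end{equation}

Compose $\varphi$ with the projection $T^j\to P\otimes_kD^j$, and restrict it to the subcomplex $(P\otimes_k\bigwedge P_1)(-j)\otimes_kC$ given by the Koszul complex of $P$. Since $D^j$ has weight $j$, the resulting morphism is induced by $k$-linear maps
\[
\textstyle\varphi_i\colon\bigwedge^iP_1\otimes_kC\lar D^j_i\,.
\]
View $\eta\in k^n$ as the functional on $P_1$ with $y_\alpha\mapsto\eta_\alpha$, and let $\iota_\eta$ be contraction with it. Compatibility with the differentials means that
\begin{equation}
\label{eq:commute}
U_\eta\varphi_i=\varphi_{i-1}\iota_\eta\qquad\text{for all $\eta\in k^n$ and $i\ge1$.}
\end{equation}
The map $\varphi_0\colon C\to C\otimes_kk[x,t]_j$ is injective, by \eqref{eq:bottom} and because $\sigma\ne0$. In particular $N\ge1$, so in proving \eqref{eq:key} we may assume $\kappa\ge0$.

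Fix $\omega\in k^{a+m}$ and apply Lemma~\ref{le:specialize}. Choose a subspace $L\subseteq L_\omega$ of rank $\kappa$, and a subspace $V\subseteq P_1$ such that the pairing between $L$ and $V$ is perfect. Let $C_\omega\subseteq C$ be a complement of $\Ker(\rho_\omega\varphi_0)$. We show by induction on $i$ that $\rho_\omega\varphi_i$ is injective on $\bigwedge^iV\otimes_kC_\omega$. For $i=0$ this holds by the choice of $C_\omega$. Let $i\ge1$, and let $v\in\bigwedge^iV\otimes_kC_\omega$ satisfy $\rho_\omega\varphi_i(v)=0$. For $\eta\in L$, formula \eqref{eq:commute} and Lemma~\ref{le:specialize}(2) give
\[
\rho_\omega\varphi_{i-1}(\iota_\eta v)=\rho_\omega U_\eta\varphi_i(v)=0\,.
\]
Hence $\iota_\eta v=0$, by induction. As this holds for all $\eta\in L$, and $L$ is dual to $V$, one gets $v=0$. Comparing ranks and using Lemma~\ref{le:specialize}(4), we conclude that
\begin{equation}
\label{eq:one-point}
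(1+\lambda)^\kappa\rank_kC_\omega\le\mu\Bigl(\frac{1+\lambda}{1-\lambda}\Bigr)^m\,.
\end{equation}

Since $k$ is infinite, there are points $\omega_1,\dots,\omega_N$ such that no nonzero element of $k[x,t]_j$ vanishes at all of them. By Lemma~\ref{le:specialize}(3) and the injectivity of $\varphi_0$, the kernels of the maps $\rho_{\omega_h}\varphi_0$ intersect in zero. Therefore $\mu\le\sum_{h=1}^N\rank_kC_{\omega_h}$. Summing \eqref{eq:one-point} over these points and dividing by $\mu$ yields \eqref{eq:key}.

It remains to estimate. As $a+m\le2c$ and $j\le c$, one has
\[
N\le\binom{3c}{c}\le\Bigl(\frac{27}4\Bigr)^c\,;
\]
the second inequality holds because $\binom{3c}{c}(\frac13)^c(\frac23)^{2c}\le1$. With $\lambda=2/3$, inequality \eqref{eq:key} reads $(5/3)^\kappa\le5^mN$. Now $\kappa\ge e-a-g+m$, and $a+m\le2c$ and $m\le c$, so
\[
\Bigl(\frac53\Bigr)^{e-g}\le N\Bigl(\frac53\Bigr)^{a+m}\Bigl(\frac95\Bigr)^m
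\le\Bigl(\frac{27}4\cdot\frac{25}9\cdot\frac95\Bigr)^c=\Bigl(\frac{135}4\Bigr)^c<\Bigl(\frac53\Bigr)^{7c}\,.
\]
In the same way, from $\kappa\ge e-a-\ell$ one gets
\[
\Bigl(\frac53\Bigr)^{e-\ell}\le N\Bigl(\frac53\Bigr)^{a+m}3^m
\le\Bigl(\frac{225}4\Bigr)^c<\Bigl(\frac53\Bigr)^{8c}\,.
\]
The strict inequalities hold since $c\ge1$, $(5/3)^7>35$, and $(5/3)^8>59$.
\end{proof}

When $m=0$ no Clifford module is needed, and the error term can be reduced.

\begin{proposition}
\label{pr:linear}
If $R$ is Koszul and $I$ lies in an ideal generated by $a$ linear forms, then $\pdim_QR\le g+\max\{a-3,0\}$. In particular, $\pdim_QR\le g$ when $a\le3$.
\end{proposition}

\begin{proof}
The hypothesis survives the reduction in Remark~\ref{re:reduction}, and we may assume that the linear forms are independent. Their span $G$ is admissible, with $m=0$. Thus $C=k$ and $T=Q[X]$, and $T^j=(Y)^j$. Set $S:=k[x_1,\dots,x_a]$. As $e=n+a$, we have to prove that $g-n\ge\min\{a,3\}$.

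Consider the morphism $\varphi$ of Lemma~\ref{le:socle} in homological degrees zero and one. It gives a form $\sigma\in S_j\setminus I$ and, for each $v\in Q_1$, a vector $h(v)\in(S_{j-1})^g$ such that
\begin{equation}
\label{eq:socle}
v\sigma=\sum_{l=1}^gh_l(v)f_l\,.
\end{equation}
Write $f_l=f_l'+f_l''$ with $f_l'\in S_2$ and $f_l''\in S_1\otimes_kP_1$. These elements define $S$-linear maps $\psi'\colon S^g\to S$ and $\psi''\colon S^g\to S\otimes_kP_1$. Taking $v\in P_1$ in \eqref{eq:socle} shows that $\sigma$ annihilates the cokernel of $\psi''$. Hence $F:=\Ker\psi''$ is a reflexive $S$-module of rank $g-n$. The ideal $\fa:=\psi'(F)$ is contained in $I$, so $\sigma\notin\fa$. Taking $v\in S_1$ in \eqref{eq:socle} shows that $S_1\sigma\subseteq\fa$. Therefore $\depth S/\fa=0$ and $\fa\ne0$; in particular, $F$ has rank at least one.

If $F$ has rank one, then it is free, so $\fa$ is principal and $a=1$. Suppose $F$ has rank two and $a\ge3$. The kernel $F'$ of $F\to\fa$ is reflexive of rank one, hence free. Then $\depth\fa\ge\min\{\depth F,\depth F'-1\}\ge2$, which contradicts $\depth S/\fa=0$. Thus the rank of $F$ is at least $\min\{a,3\}$.
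\end{proof}

We close by comparing the upper bounds with the algebras in Remark~\ref{re:sharp}. An affirmative answer to Question~\ref{qu:aci} would mean that both lower bounds below are equalities.

\begin{corollary}
\label{co:asymptotic}
Fix a field $k$ and integers $1\le c\le g$. As $R$ ranges over the Koszul $k$-algebras of codimension $c$ defined by $g$ quadrics, one has $\max\reg_QR=c$ and
\[
g\le\max\pdim_QR<g+7c\,,\qquad 2^g\le\max\sum_i\beta^Q_i(R)<2^{g+10c}\,.
\]
\end{corollary}

\begin{proof}
The lower bounds come from Remark~\ref{re:sharp}. The upper bounds on regularity and projective dimension are Theorems~\ref{th:reg} and~\ref{th:pd}. By Theorem~\ref{th:betti}, the sum of the Betti numbers is at most $\binom{3c}{c}2^{\pdim_QR}$, which is less than $2^{3c}\cdot2^{g+7c}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH}
T.~Ananyan and M.~Hochster, \emph{Strength conditions, small subalgebras, and Stillman bounds in degree $\le4$}, Trans. Amer. Math. Soc. \textbf{373} (2020), 4757--4806.

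\bibitem{An}
Y.~Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 71--93.

\bibitem{Av}
L.~L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Mod. Birkh\"auser Class., Birkh\"auser, Basel, 2010, 1--118.

\bibitem{ACI}
L.~L. Avramov, A.~Conca, and S.~B. Iyengar, \emph{Free resolutions over commutative Koszul algebras}, Math. Res. Lett. \textbf{17} (2010), 197--210.

\bibitem{Ba}
J.~Backelin, \emph{Relations between rates of growth of homologies}, Research Reports in Mathematics \textbf{25}, Stockholm University, 1988.

\bibitem{BoH}
R.~B{\o}gvad and S.~Halperin, \emph{On a conjecture of Roos}, Algebra, algebraic topology and their interactions, Lecture Notes in Math. \textbf{1183}, Springer, Berlin, 1986, 120--127.

\bibitem{BHI}
A.~Boocher, S.~H. Hassanzadeh, and S.~B. Iyengar, \emph{Koszul algebras defined by three relations}, Homological and computational methods in commutative algebra, Springer INdAM Ser. \textbf{20}, Springer, Cham, 2017, 53--68.

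\bibitem{BGP}
B.~Briggs, E.~Grifo, and J.~Pollitz, \emph{Bounds on cohomological support varieties}, arXiv:2210.15574.

\bibitem{Br}
W.~Bruns, \emph{On the Koszul algebra of a local ring}, Illinois J. Math. \textbf{37} (1993), 278--283.

\bibitem{BH}
W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge Studies in Advanced Mathematics \textbf{39}, Cambridge University Press, Cambridge, 1993.

\bibitem{BEH}
R.-O. Buchweitz, D.~Eisenbud, and J.~Herzog, \emph{Cohen--Macaulay modules on quadrics}, Singularities, representation of algebras, and vector bundles, Lecture Notes in Math. \textbf{1273}, Springer, Berlin, 1987, 58--116.

\bibitem{CDR}
A.~Conca, E.~De Negri, and M.~E. Rossi, \emph{Koszul algebras and regularity}, Commutative algebra, Springer, New York, 2013, 285--315.

\bibitem{GMM}
Z.~Greif, P.~Mantero, and J.~McCullough, \emph{A linear bound on the projective dimension of height 3 quadratic ideals}, arXiv:2605.15992.

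\bibitem{HV}
H.~T. H\`a and A.~Van Tuyl, \emph{Monomial ideals, edge ideals of hypergraphs, and their graded Betti numbers}, J. Algebraic Combin. \textbf{27} (2008), 215--245.

\bibitem{HUB}
J.~Herzog, B.~Ulrich, and J.~Backelin, \emph{Linear maximal Cohen--Macaulay modules over strict complete intersections}, J. Pure Appl. Algebra \textbf{71} (1991), 187--202.

\bibitem{Ho}
M.~Hochster, \emph{Topics in the homological theory of modules over commutative rings}, CBMS Regional Conference Series in Mathematics \textbf{24}, Amer. Math. Soc., Providence, 1975.

\bibitem{HMMS}
C.~Huneke, P.~Mantero, J.~McCullough, and A.~Seceleanu, \emph{The projective dimension of codimension two algebras presented by quadrics}, J. Algebra \textbf{393} (2013), 170--186.

\bibitem{Ke}
G.~R. Kempf, \emph{Some wonderful rings in algebraic geometry}, J. Algebra \textbf{134} (1990), 222--224.

\bibitem{Ko}
J.~Koh, \emph{Ideals generated by quadrics exhibiting double exponential degrees}, J. Algebra \textbf{200} (1998), 225--245.

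\bibitem{MM}
P.~Mantero and M.~Mastroeni, \emph{Betti numbers of Koszul algebras defined by four quadrics}, J. Pure Appl. Algebra \textbf{225} (2021); arXiv:1910.01674.

\bibitem{Ma}
M.~Mastroeni, \emph{Koszul almost complete intersections}, J. Algebra \textbf{501} (2018), 285--302.

\bibitem{MP}
J.~McCullough and I.~Peeva, \emph{Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018), 473--496.

\end{thebibliography}

\end{document}
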